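\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bS}{\mathbb S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Gra}{\mathsf{Gra}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\Ger}{\mathsf{Ger}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Hoch}{\mathsf{Hoch}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}

\begin{document}

\title{From the pair of pants to\\ formality maps in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute in closed form the action of all degree zero cocycles of the Kontsevich graph complex on a family of finite-dimensional Poisson structures. These structures have two odd coordinates and are parametrized by pairs of vector fields. The action turns out to be the standard action of the Grothendieck--Teichm\"uller group on the fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. We then apply this formula to formality maps on an affine space of fixed dimension $d$. Their classification by Drinfeld associators fails for every $d$, and for $d\geq 4$ the quotient of the Grothendieck--Teichm\"uller Lie algebra which survives has intermediate growth.
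\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Graph flows, Poisson superspaces and the Grothendieck--Teichm\"uller group}
Let $M$ be a finite-dimensional $\Z$-graded affine space over a field $\K$ of characteristic zero, and let $\cT(M)$ be its algebra of polynomial polyvector fields. A degree zero cocycle $\gamma$ of weight $N$ in the graph complex $\GC_2$ is a linear combination of graphs with $N+1$ vertices and $2N$ edges. M.\ Kontsevich \cite{Ko1} observed that $\gamma$ acts on $\cT(M)$ as an $L_\infty$ derivation. It therefore assigns to each Poisson bivector $\pi$ an infinitesimal deformation
$$
Q_\gamma(\pi)=\tfrac1{(N+1)!}\,\gamma(\pi,\ldots,\pi).
$$
T.\ Willwacher \cite{Wi1} constructed an isomorphism $\gamma\mapsto\psi_\gamma$ from $H^0(\GC_2)$ to the Lie algebra $\grt_1$ of the Grothendieck--Teichm\"uller group $GRT_1$. Elements of $\grt_1$ are Lie polynomials $\psi(v_1,v_2)$. They act on the free Lie algebra $\ff$ on $v_1,v_2$, which is the graded Lie algebra of $\pi_1(\mathbb P^1\setminus\{0,1,\infty\})$, by the derivations
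$$
D_\psi(v_1)=0,\qquad D_\psi(v_2)=[v_2,\psi]
$$
of V.\ Drinfeld and Y.\ Ihara \cite{Dr}.

The action on Poisson structures is well understood at the universal level. A.\ Andersson and S.\ Merkulov \cite{AM} proved that $GRT_1$ acts faithfully, up to homotopy, on the wheeled prop of graded formal Poisson structures; see also \cite{Wi2,KM}. Such results do not say what happens to a given Poisson structure. V.\ Dolgushev, C.\ Rogers and T.\ Willwacher \cite{DRW} computed the related action on the cohomology of the sheaf of polyvector fields of a variety. It is given by odd Chern characters and factors through the abelianization of $\grt_1$. For Poisson bivectors, the flows of the first few cocycles have been computed in many examples, and they were coboundaries each time \cite{Ki,JK}.

We compute the flows of all cocycles on the following family. Let $X$ be the graded space with coordinates $e_1,e_2,e_3$ of degrees $1,-1,0$, and let $Z=\A^m$. Any two vector fields $V_1,V_2$ on $Z$ define a Poisson structure $\pi(V_1,V_2)$ on $X\times Z$ by
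\begin{equation}\label{bracket}
\{e_1,e_2\}=e_3,\quad \{h,e_i\}=V_i(h)\,e_i\ \ (i=1,2),\quad
\{h,e_3\}=(V_1+V_2)(h)\,e_3-[V_1,V_2](h)\,e_1e_2 .
\end{equation}
Here $h$ is a function on $Z$, and all other brackets of generators vanish.

\subsubsection{\bf Theorem}\label{main}
{\em Let $\gamma\in\GC_2$ be a homogeneous cocycle of degree zero, and put $\psi=\psi_\gamma$ and $\pi=\pi(V_1,V_2)$. There is a vector field $Y$ on $X\times Z$, given by a differential polynomial in $V_1$ and $V_2$, such that
$$
Q_\gamma(\pi)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\pi\big(V_1,\ V_2+\varepsilon\,[V_2,\psi(V_1,V_2)]\big)+[\pi,Y].
$$
This cocycle is a coboundary if and only if there is a vector field $Y_0$ on $Z$ with $[V_1,Y_0]=0$ and $[V_2,Y_0]=[V_2,\psi(V_1,V_2)]$.}

\smallskip

Willwacher's isomorphism depends on conventions through one sign in each weight. We choose these signs so that none appears in the formula.

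\subsubsection{\bf Corollary}\label{group}
{\em Let $\gamma\in\GC_2$ be any cocycle of degree zero, and write the automorphism $\exp(D_{\psi_\gamma})$ as $v_1\mapsto v_1$, $v_2\mapsto g^{-1}v_2g$ with $g\in GRT_1$. Then $\exp(\gamma)$ sends $\hbar\pi(V_1,V_2)$ to a structure gauge equivalent to $\hbar\pi(V_1,g^{-1}V_2\,g)$, where $g=g(\hbar V_1,\hbar V_2)$.}

\smallskip

For example, take $V_1=\p_t$ and $V_2=t^3\p_t$ on the line. The tetrahedron corresponds to a non-zero multiple of $\psi=[v_1+v_2,[v_1,v_2]]$, and $[V_2,\psi(V_1,V_2)]=-(12t^3+3t^6)\p_t$. This is not a multiple of $[V_2,\p_t]$. So the tetrahedral flow is non-trivial on a polynomial Poisson structure of dimension $(2|2)$.

The family (\ref{bracket}) is suggested by mirror symmetry. After the odd coordinates are exchanged with their momenta, the bivector $e_3\,\p_{e_1}\p_{e_2}$ becomes the function $xyz$ on $\A^3$. This potential is mirror to the pair of pants $\mathbb P^1\setminus\{0,1,\infty\}$ \cite{AAEKO,Sh}. The structures (\ref{bracket}) then correspond to the connections on the pair of pants with residues $V_1$, $V_2$ and $-V_1-V_2$. No result on mirror symmetry is used in the proof.

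\subsection{Homotopy classification of formality maps in fixed dimension}
A formality map \cite{Ko2} is called {\em stable} if it is given by graphs, by the same formula in all dimensions. By a theorem of V.\ Dolgushev \cite{Do}, reproved and extended in \cite{AM}, the homotopy classes of stable formality maps form a torsor over $\exp H^0(\GC_2)\cong GRT_1$. They are thus classified by Drinfeld associators. The family (\ref{bracket}) sees the whole of this classification.

\subsubsection{\bf Corollary}\label{star}
{\em Suppose that two stable formality maps are not homotopic, and that their difference in $GRT_1$ starts in weight $N$. Then for every $m\geq N/2+1$ there are vector fields $V_1,V_2$ on $\A^m$ such that the two quantizations of $\hbar\pi(V_1,V_2)$ are inequivalent. If $N=3$, one can take $V_1=\p_t$ and $V_2=t^3\p_t$ on the line.}

\smallskip

The last case covers the original formality map of M.\ Kontsevich and the logarithmic one, whose associators differ in weight $3$ \cite{ARTW,RW}.

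Our second topic is what remains of the classification on one ordinary, ungraded affine space $\A^d$. Let $\fk_d\subset\grt_1$ be the kernel of the map from $H^0(\GC_2)$ to the Chevalley--Eilenberg cohomology of $\cT(\A^d)$ with adjoint coefficients. It consists of the infinitesimal changes of the associator which do not change the homotopy class of the formality map on $\A^d$. Let $r_d(N)$ be the dimension of the weight $N$ part of $\grt_1/\fk_d$. Recall that $\grt_1$ contains elements $\sigma_n=\ad_{v_1}^{\,n-1}(v_2)+\ldots$ of every odd weight $n\geq3$, where the omitted terms contain $v_2$ at least twice \cite{Dr}. By F.\ Brown's theorem \cite{Br}, $\grt_1$ contains a free Lie algebra with one generator in each of these weights, so it grows exponentially.

\subsubsection{\bf Theorem}\label{fixed}
{\em
\begin{itemize}
\item[(i)] For every $d$ there is a constant $C$ with $r_d(N)\leq\exp(CN^{d/(d+1)})$. Moreover, there are non-homotopic stable formality maps which coincide identically on $\A^d$.
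\item[(ii)] Let $d\geq4$ and $\psi\in\fk_d$. Then $[v_2,\psi]$ is a polynomial identity of the Lie algebra of vector fields on $\A^{d-3}$. In particular, $\fk_d$ vanishes in all weights $N\leq 2d-8$.
\item[(iii)] Let $d\geq4$. Then $\fk_d$ contains no $\sigma_n$ and no $[\sigma_n,\sigma_{n'}]$ with $n\neq n'$. There is a constant $c>0$ such that $\sum_{n\leq N}r_d(n)\geq\exp(cN^{1/4})$ for all large $N$.
\end{itemize}}

\smallskip

Thus in each dimension $d\geq 4$ the Lie algebra $\grt_1/\fk_d$ grows faster than any polynomial and slower than any exponential. Part (ii) is an effective form of the stable non-triviality of graph cocycles \cite{Wi2}. Part (iii) is close in spirit to the theorem of A.\ Kirillov, M.\ Kontsevich and A.\ Molev \cite{KKM} that two generic vector fields on the line generate a Lie algebra of intermediate growth.

\subsection{Some notation}
We grade $\cT(M)$ so that on an ungraded space a $k$-vector has degree $k$. The Schouten bracket then has degree $-1$, and Maurer--Cartan (MC) elements have degree $2$. We write $\Vect(Z)$ for the polynomial vector fields on $Z$, and $U=\K\langle v_1,v_2\rangle$ for the enveloping algebra of $\ff$. We put
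$$
\bar U=U/(v_1U+Uv_2).
$$
The Lie bracket of $\grt_1$ is the one for which $\psi\mapsto D_\psi$ is a morphism of Lie algebras. In \S\S3 and 4, $\gamma$ is a fixed cocycle of degree zero and weight $N\geq3$, and the symbol $\pm$ denotes a sign which depends only on $N$ and on conventions.

\section{\bf Poisson structures attached to the pair of pants}

\subsection{The algebra $G$}\label{G}
Put $G=\cT(X)$ and
$$
x=\p/\p e_1,\qquad y=\p/\p e_2,\qquad z=e_3 .
$$
Let $\xi_x,\xi_y,\xi_z$ be the conjugate variables, which up to sign are $e_1$, $e_2$ and $\p/\p e_3$. Then $G=\K[x,y,z,\xi_x,\xi_y,\xi_z]$. The variables $x,y,z$ have degrees $0,2,0$, and $\xi_x,\xi_y,\xi_z$ have degrees $1,-1,1$. Graph operations use only the pairing between conjugate variables. Hence, {\em once degrees are reduced modulo $2$, the algebras $\cT(X\times\A^m)$ and $\cT(\A^{m+3})$ are isomorphic, compatibly with all graph operations.}

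The element $W=xyz$ is a linear Poisson bivector on $X$. We equip $G$ with the differential $d=[W,\ ]$. Give $x,y,z$ the multidegrees $(1,0,0),(0,1,0),(0,0,1)$, and give the $\xi$'s the opposite ones. Let $T$ be the two-dimensional torus of rescalings of $x,y,z$ which preserve $W$. A $T$-weight is a multidegree modulo $\Z(1,1,1)$. Put
$$
\theta_x=x\xi_x,\quad\theta_y=y\xi_y,\quad\theta_z=z\xi_z,\qquad
\theta_1=\theta_x-\theta_z,\quad\theta_2=\theta_y-\theta_z .
$$
The fields $\theta_1,\theta_2$ generate $T$. The three elements $d\theta_x,d\theta_y,d\theta_z$ are equal to each other, and to $W$ up to sign. Let $\eta$ be the multiple of $\xi_x\xi_y\xi_z$ determined by
$$
d\eta=-(\theta_x\theta_y+\theta_y\theta_z+\theta_z\theta_x)=-\theta_1\theta_2 .
$$
The subalgebra of invariants is
\begin{equation}\label{inv}
G^T=\K[W]\ot\Lambda(\theta_x,\theta_y,\theta_z)\ \oplus\ \K\eta .
\end{equation}
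On $G^T$ the degree coincides with the polyvector degree. Its part of degree $0$ is $\K$, and its part of degree $1$ is spanned by $\theta_x,\theta_y,\theta_z,\eta$.

\subsection{The Poisson structures}
Consider the subspace
$$
\cK=\mathrm{span}\langle1,\ \theta_1,\ \theta_2,\ \eta,\ \theta_1\theta_2\rangle\subset G^T .
$$
We have $\theta_i\eta=\eta^2=0$, and all brackets among $\theta_1,\theta_2,\eta$ vanish. So $\cK$ is a dg Gerstenhaber subalgebra with zero bracket, in which any product of three elements of positive degree is zero. Its cohomology is that of the pair of pants.

It follows that $\cK\ot\Vect(Z)$ is a dg Lie subalgebra of $(\cT(X\times Z),d)$. We normalize signs so that its bracket is the usual one on the tensor product of a commutative algebra and a Lie algebra. Then
$$
\beta=\theta_1V_1+\theta_2V_2+\eta\,[V_1,V_2]
$$
is an MC element, and $\pi=W+\beta$ is a Poisson bivector. It is the bivector $\pi(V_1,V_2)$ of (\ref{bracket}), up to the sign of $e_3$ and a common sign of $V_1,V_2$. These signs affect only the sign of $\psi$ in each weight. The derivative of $\pi$ in a direction $(U_1,U_2)$ is
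$$
\dot\beta(U_1,U_2)=\theta_1U_1+\theta_2U_2+\eta\big([U_1,V_2]+[V_1,U_2]\big).
$$

\subsubsection{\bf Lemma}\label{cob}
{\em One has $\dot\beta(U_1,U_2)=[\pi,Y]$ for some $Y\in\cT(X\times Z)$ if and only if there is $Y_0\in\Vect(Z)$ with $U_i=[V_i,Y_0]$ for $i=1,2$.}

\begin{proof}
For $Y_0\in\Vect(Z)$, the bracket $[\pi,Y_0]$ equals $\dot\beta([V_1,Y_0],[V_2,Y_0])$ up to sign. This proves one implication.

For the other, we may assume that $Y$ is $T$-invariant and of degree $1$. By (\ref{inv}), $Y$ is the sum of a vector field $Y_0$ on $Z$ and of terms $ch$, where $c\in G^T$ has degree $1$ and $h$ is a function on $Z$. We have $[\theta_i,c]=0$ and $[\eta,c]\in\K\eta$. So the terms $[\pi,ch]$ do not contribute to the coefficients of $\theta_x$ and $\theta_y$. Comparing these coefficients gives the claim, after changing the sign of $Y_0$ if necessary.
\end{proof}

\subsection{Two facts about Lie polynomials}
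Both are known; for the first one compare \cite{Sc}.

\subsubsection{\bf Lemma}\label{lie}
{\em Let $u\in\ff$ be homogeneous of degree at least $2$.
\begin{itemize}
\item[(i)] If $u\in v_iU+Uv_i$, then $u=[v_i,g]$ for some $g\in\ff$.
\item[(ii)] If $u\in v_1U+Uv_2$, then $u=0$.
\end{itemize}}

\begin{proof}
(i) Let $i=1$. We may assume that $u$ has degree $r\geq1$ in $v_2$. It is a Lie polynomial in the free generators $w_j=\ad_{v_1}^j(v_2)$. Encode the word $v_1^{n_0}v_2v_1^{n_1}\cdots v_2v_1^{n_r}$ by the monomial $s_0^{n_0}\cdots s_r^{n_r}$. The products of $r$ generators $w_j$ then span the polynomials in the differences $s_{k-1}-s_k$, and $\ad_{v_1}$ is multiplication by $s_0-s_r$.

The hypothesis says that the polynomial of $u$ vanishes for $s_0=s_r=0$. By translation invariance it is divisible by $s_0-s_r$. Thus $u=[v_1,g]$ with $g$ an associative polynomial in the $w_j$. The Dynkin projection onto Lie polynomials in the $w_j$ commutes with the derivation $w_j\mapsto w_{j+1}$. So we may replace $g$ by its projection.

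(ii) The shuffle algebra is generated by the two letters and by the words which begin with $v_2$ and end with $v_1$; see \cite[Ch.~6]{Re}. A Lie polynomial is orthogonal to all non-trivial shuffle products. By hypothesis $u$ is also orthogonal to the generators.
\end{proof}

\section{\bf Deformation complexes and graph complexes}

\subsection{Reminder on operads of graphs}
The space $\Gra(n)$ is spanned by graphs on $n$ labelled vertices, with no loop edges and with odd edges of degree $-1$. The operad $\Gra$ acts on $\cT(M)$, each edge acting by the bidifferential operator which defines the Schouten bracket. On $\cT(M_1\times M_2)=\cT(M_1)\ot\cT(M_2)$ it acts through the coproduct $\Gra\to\Gra\ot\Gra$, which colours each edge by $1$ or $2$ in all possible ways.

In the dg operad $\Graphs$ a graph may also have unlabelled {\em internal} vertices of degree $2$. They must be at least trivalent, and each connected component must contain a labelled, or {\em external}, vertex. If $\alpha$ is an MC element, then $\Graphs$ acts on $(\cT(M),[\alpha,\ ])$ by placing $\alpha$ at the internal vertices \cite{Wi1,DW}. The natural map $\Ger\to\Graphs$ from the Gerstenhaber operad is a quasi-isomorphism \cite{Ko3,LV}.

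\subsection{Deformation complexes}\label{def}
Let $P$ be a dg operad which receives a map from the operad of Lie algebras with bracket of degree $-1$. The deformation complex of this map is
$$
\Def(P)=\prod_{n\geq1}P(n)^{\bS_n}[2-2n].
$$
A cochain $c$ can be evaluated on a degree $2$ element $\beta$ of a $P$-algebra by $c(\beta)=\sum_n\frac1{n!}c_n(\beta,\ldots,\beta)$. If $R=d\beta+\frac12[\beta,\beta]$, then
\begin{equation}\label{delta}
(\delta c)(\beta)=d\,c(\beta)+[\beta,c(\beta)]-(-1)^{|c|}\,\p_R\,c(\beta),
\end{equation}
where $\p_R$ is the derivative in the direction $R$. The complex $\GC_2$ is the subcomplex of $\Def(\Gra)$ spanned by connected graphs with all vertices at least trivalent.

We use the operads $P=P_1\ot P_2$, where each $P_i$ is $\Ger$ or $\Graphs$. They act on tensor products of algebras, with the usual bracket of a tensor product of Gerstenhaber algebras. Their elements are graphs with edges of two colours. The {\em weight} of a graph is the number of edges minus the number of vertices plus one. It is preserved by $\delta$.

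A cochain of weight $N$ and degree $r$ has $N+1+r$ vertices in total. So in each weight these complexes are finite-dimensional in each degree. Filtering by arity shows that the natural maps between all four complexes $\Def(P_1\ot P_2)$ are quasi-isomorphisms in each weight. By the Koszul self-duality of $\Ger$, the complex $\Def(P_1\ot\Ger)$ is the deformation complex of the map $\Ger_\infty\to P_1$.

Kill the product in the second factor $\Ger$, and embed the remaining Lie operad into the associative one. This gives a map of complexes
$$
\Def(P_1\ot\Ger)\longrightarrow\Hoch(P_1)=\prod_{n\geq1}P_1(n)[1-n]
$$
to the Hochschild complex of the operad $P_1$ with its multiplication. We denote a cochain and its image by the same letter. Let $G'$ be a $P_1$-algebra and $\mathsf B$ an associative algebra. Then formula (\ref{delta}) holds for Hochschild cochains and odd elements of $G'\ot\mathsf B$, with the commutator as bracket.

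\subsection{Reminder on Willwacher's isomorphism}
Let $\ft_n$ be the Drinfeld--Kohno Lie algebra with generators $t_{ij}$, and let $C(\ft)$ be the operad of its Chevalley--Eilenberg chains. There is a quasi-isomorphism $\Ger\to C(\ft)$ which sends the product to $1$ and the bracket to $t_{12}$ \cite{Ta}. The dual of $\Ger(n)$ is the Arnold algebra, whose odd generators $\omega_{ij}=\omega_{ji}$ are dual to the $t_{ij}$.

Let $q\in\Graphs(1)$ be the operation $\beta\mapsto[\beta,Q_\gamma(\alpha)]$. It is obtained by making all vertices of $\gamma$ internal and attaching one external vertex by one edge. It defines cocycles of degree $1$ and weight $N$,
$$
q_1=q\ot1\in\Def(\Graphs\ot\Ger),\qquad q_2=1\ot q\in\Def(\Ger\ot\Graphs).
$$
We need the following two facts from \cite[Theorems 1.1 and 1.2 and their proofs]{Wi1}; see also \cite{SW}. Degree $r$ in $\Def(\Ger\ot\Ger)$ is degree $r-1$ in the complex of derivations of $\Ger_\infty$ used there.
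\begin{itemize}
\item[(W1)] $H^0(\Def(\Ger\ot\Ger))$ is one-dimensional, and it has weight $1$.
\item[(W2)] Let $\Psi\in\Def(\Ger\ot\Ger)$ be a cocycle cohomologous to $q_1$. Its image in $\Hoch(C(\ft))$ is cohomologous to the chain $\pm\psi_\gamma(t_{12},t_{23})\in C_1(\ft_3)$.
\end{itemize}
We take $\Psi$ of weight $N$. Its image in $\Hoch(\Ger)$ is then an element of $\Ger(N+2)$ with $N$ brackets. The next lemma recovers $\psi_\gamma$ from this element. It is an algebraic form of the expression of an associator by iterated integrals; compare \cite{Al}.

Label the inputs in arity $k+2$ by $L,1,\ldots,k,R$. For $1\leq i\leq k$ let $A_i:\ft_{k+2}\to\ff$ be the morphism of Lie algebras which forgets all points except $L,i,R$ and then kills the centre:
$$
A_i(t_{Li})=v_1,\qquad A_i(t_{iR})=v_2,\qquad A_i(t_{LR})=-v_1-v_2 .
$$
It sends the other generators to zero. We regard $A_i$ as a $U$-valued $1$-cochain of $\ft_{k+2}$, so that $dA_i=-A_i^2$. On the generators it is the form
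\begin{equation}\label{A}
A_i=(\omega_{Li}-\omega_{LR})\,v_1+(\omega_{iR}-\omega_{LR})\,v_2 .
\end{equation}

\subsubsection{\bf Lemma}\label{kz}
{\em In $\bar U$ one has $\langle\Psi,A_1\cdots A_N\rangle=\pm\psi_\gamma(v_1,v_2)$.}

\begin{proof}
The degree $1$ part of $\Hoch(C(\ft))$ is the product of the spaces $C_k(\ft_{k+2})$. For $c\in C_k(\ft_{k+2})$ put $\kappa_k(c)=\langle c,A_1\cdots A_k\rangle\in\bar U$. We claim that, for suitable signs $\epsilon_k$, the functional $\sum_k\epsilon_k\kappa_k$ vanishes on coboundaries of weight $N$.

Let $c\in C_{k+1}(\ft_{k+2})$. The value of $\kappa_k$ on its Chevalley--Eilenberg boundary is, up to an overall sign, the alternating sum of the terms $\langle c,A_1\cdots A_i^2\cdots A_k\rangle$. The value of $\kappa_{k+1}$ on the coface which doubles the point $i$ is the $i$-th of these terms. So the two contributions cancel for a suitable choice of $\epsilon_{k+1}/\epsilon_k$.

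Four cofaces remain. If one doubles $L$ or adds a new last point, then the pull-back of the first factor $A_1$ takes values in $\K v_1$. If one doubles $R$ or adds a new first point, then the pull-back of the last factor $A_{k+1}$ takes values in $\K v_2$. These four terms vanish in $\bar U$, which proves the claim.

Since $\kappa_1(\psi(t_{12},t_{23}))=\psi(v_1,v_2)$, the lemma follows from (W2).
\end{proof}

\subsection{A K\"unneth formula for graph flows}
Let $\alpha_i\in\cT(M_i)$ be MC elements, and let $\beta\in\cT(M_1\times M_2)$ have degree $2$. Expanding by multilinearity gives
\begin{equation}\label{Gamma}
Q_\gamma(\alpha_1+\alpha_2+\beta)=Q_\gamma(\alpha_1)+Q_\gamma(\alpha_2)+\Gamma(\beta).
\end{equation}
Here $\Gamma$ is the sum over all ways to colour the edges of $\gamma$ by $1$ and $2$, and to declare each vertex external, internal of type $1$, or internal of type $2$. An internal vertex of type $i$ may meet only edges of colour $i$, and at least one vertex must be external. The graphs in $\gamma$ are connected and at least trivalent. Hence $\Gamma$ is a cochain of degree $0$ and weight $N$ in $\Def(\Graphs\ot\Graphs)$.

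Apply the same expansion to the identity of graphs $\delta\gamma=0$, and keep the terms which contain $\beta$. In the term $[\beta,c(\beta)]$ of (\ref{delta}), the first two summands of (\ref{Gamma}) produce $q_1+q_2$. All other terms form $\delta\Gamma$. Thus
\begin{equation}\label{dGamma}
\delta\Gamma=-q_1-q_2 .
\end{equation}

\subsubsection{\bf Proposition}\label{kunneth}
{\em There are a cocycle $\Psi\in\Def^1(\Ger\ot\Ger)$ and cochains
$$
H\in\Def^0(\Graphs\ot\Ger),\qquad H'\in\Def^0(\Ger\ot\Graphs),\qquad\Theta\in\Def^{-1}(\Graphs\ot\Graphs),
$$
all of weight $N$, such that $\delta H=q_1-\Psi$ and $\Gamma=-H-H'+\delta\Theta$.}

\begin{proof}
By the quasi-isomorphisms of \S\ref{def} we can write $q_1=\Psi+\delta H$ and $q_2=\Psi'+\delta H'$, where $\Psi,\Psi'$ are cocycles in $\Def(\Ger\ot\Ger)$. By (\ref{dGamma}) the sum $\Psi+\Psi'$ is exact in $\Def(\Graphs\ot\Graphs)$, and hence in $\Def(\Ger\ot\Ger)$. After changing $H'$ we may assume that $\Psi'=-\Psi$. Then $\Gamma+H+H'$ is a cocycle of degree $0$ and weight $N\geq3$. It is exact by (W1).
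\end{proof}

The point of this proposition is that $H$ acts on the second factor through Gerstenhaber operations only. So it can be evaluated on the free Lie algebra.

\section{\bf Computation of the flow}

\subsection{The flow is tangent to the family}
Take $M_1=X$, $\alpha_1=W$, $M_2=Z$ and $\alpha_2=0$. We have $Q_\gamma(W)=0$, because $N+1$ linear bivectors cannot absorb $2N$ derivatives of their coefficients. In particular, $q$ acts by zero.

The operad $\Ger$ acts on $\cK$ through its product only. Since $\alpha_2=0$, each term of $H'(\beta)$ has $N+1$ external vertices. It therefore contains a product of $N+1$ elements of $\cK$ of degree $1$, and so $H'(\beta)=0$. In the same way $\Psi(\beta)=0$. Now (\ref{Gamma}) and Proposition \ref{kunneth} give
\begin{equation}\label{flow}
Q_\gamma(\pi)=-H(\beta)+[\pi,\Theta(\beta)].
\end{equation}
The element $\Theta(\beta)$ is $T$-invariant and has degree $1$. So it is a vector field, and it is a differential polynomial in $V_1,V_2$.

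To compute $H(\beta)$ we may replace $\cT(Z)$ by the Gerstenhaber algebra $\Lambda^\bullet\ff$, and $V_i$ by $v_i$. We do so until the end of \S4.

\subsubsection{\bf Lemma}\label{tangent}
{\em There are $u_1,u_2\in\ff$ of degree $N+1$ such that $H(\beta)=\dot\beta(u_1,u_2)$.}

\begin{proof}
The element $H(\beta)$ is $T$-invariant and has degree $2$. It has no component in $\Lambda^0\ff$. So
$$
H(\beta)=B+\theta_xu_1+\theta_yu_2+\theta_zu_3+\eta\,u_4,\qquad B\in\Lambda^2\ff,\quad u_j\in\ff .
$$
By (\ref{delta}) we have $[\pi,H(\beta)]=q_1(\beta)-\Psi(\beta)=0$. The coefficient of $W$ in this equation gives $u_1+u_2+u_3=0$. The coefficient of $\theta_1\theta_2$ then gives $u_4=[u_1,v_2]+[v_1,u_2]$.

The coefficients of $\theta_1$ and $\theta_2$ say that $B$ is invariant under $\ff$. So the tensor components of $B$ span a finite-dimensional ideal of $\ff$. Such an ideal is zero, and hence $B=0$.

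Finally, a term of $H(\beta)$ has $N+1$ vertices, decorated by $W$, $\theta_iv_i$ or $\eta[v_1,v_2]$. If it contributes to $u_1$ or $u_2$, then by multidegree it contains as many $W$'s as $\eta$'s. So its degree in $v_1,v_2$ is $N+1$.
\end{proof}

It remains to find $u_1$ and $u_2$. We do this by evaluating the identity $\delta H=q_1-\Psi$ on a larger algebra.

\subsection{Polar parts}\label{polar}
From now on we use degrees modulo $2$. Put
$$
M_z=G[z^{-1}]/G,\qquad M_x=G[x^{-1}]/G,\qquad M_{xz}=G[x^{-1},z^{-1}]\big/\big(G[x^{-1}]+G[z^{-1}]\big),
$$
and $\tilde G=G\oplus M_z\oplus M_x\oplus M_{xz}$. Give the four summands the bidegrees $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$. Graph operations are polydifferential operators. So they extend to $\tilde G$, additively in the bidegree, if we set them equal to zero when the bidegree exceeds $(1,1)$. With the differential $[W,\ ]$, the space $\tilde G$ is an algebra over $\Graphs$, and $q$ acts on it by zero.

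Consider the odd elements
$$
a=z^{-1}\xi_y\in M_z,\qquad b=x^{-1}\xi_z\in M_x .
$$
The multidegrees of $a$, $b$ and $ab$ are $(0,-1,-1)$, $(-1,0,-1)$ and $(-1,-1,-2)$. In each of the three modules, an inverted variable has multidegree at most $-1$, and any other variable has multidegree at least $-1$. Hence none of these three multidegrees can be shifted by a non-zero multiple of $(1,1,1)$ inside its module. The $T$-weight spaces which contain $a$, $b$ and $ab$ therefore have the bases
\begin{equation}\label{bases}
\{a,\ a\theta_x\},\qquad\{b,\ \theta_yb\},\qquad\{ab,\ x^{-1}z^{-2}\xi_y\}.
\end{equation}
Each basis has one even and one odd element. Since each of these spaces lies in a single multidegree, $d$ vanishes on them. Directly from the definitions,
\begin{equation}\label{products}
a\theta_1=a\theta_x,\quad a\theta_2=a\eta=0,\qquad\theta_2b=\theta_yb,\quad\theta_1b=\eta b=0 .
\end{equation}

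Let $\mathsf B$ be the associative algebra of matrices
$$
\begin{pmatrix}0&U/v_1U&\bar U\\0&U&U/Uv_2\\0&0&0\end{pmatrix}.
$$
We call its four entries the {\em row}, the {\em middle}, the {\em column} and the {\em corner}. They are $U/v_1U$, $U$, $U/Uv_2$ and $\bar U$ respectively. Let $\lambda$ and $\mu$ be the classes of $1$ in the row and in the column, so that $\lambda v_1=0$ and $v_2\mu=0$. Put
$$
\Omega=a\,\lambda+\beta+b\,\mu\ \in\ \tilde G\ot\mathsf B .
$$
By (\ref{products}), its curvature $d\Omega+\Omega^2=ab\,\lambda\mu$ lies in the corner.

\subsubsection{\bf Lemma}\label{PsiOmega}
{\em The element $\Psi(\Omega)$ lies in the corner, and it equals $\pm ab\,\psi_\gamma(v_1,v_2)$.}

\begin{proof}
The middle entry vanishes, because $\Psi(\beta)=0$. In the other three entries all terms which involve $\eta$ vanish. Indeed, $\Psi$ has no internal vertices, and $\eta$ would move the multidegree out of the spaces (\ref{bases}).

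The remaining terms can be computed after inverting $x$, $y$ and $z$. We may use logarithmic coordinates, since Gerstenhaber operations do not depend on coordinates. Let $f_j=m_j\,F_j(\theta_x,\theta_y,\theta_z)$, where $m_j$ is a Laurent monomial of multidegree $\nu_j$. The edge from $j$ to $l$ acts by $\theta$-derivatives at one end and by multiplication by the multidegree at the other. Summing over all graphs gives, for $O\in\Ger(n)$,
$$
O(f_1,\ldots,f_n)=\Big\langle O,\ \prod_jm_j\,F_j\Big(\theta+\sum_{l\neq j}\omega_{jl}\,\nu_l\Big)\Big\rangle ,
$$
up to a sign which depends only on the number of brackets and on the parities of the inputs. Here $\theta=(\theta_x,\theta_y,\theta_z)$.

In these coordinates $a=y^{-1}z^{-1}\theta_y$ and $b=x^{-1}z^{-1}\theta_z$. So the corner entry is the pairing of $\Psi$ with
$$
x^{-1}y^{-1}z^{-2}\;\theta_y\;\prod_{i=1}^N\Big((\theta_x-\theta_z+\omega_{Li})\,v_1+(\theta_y-\theta_z+\omega_{iR})\,v_2\Big)\;(\theta_z-\omega_{LR}).
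$$
Inside the product we may make three substitutions. We may set $\theta_x=0$, because this factor cancels the pole in $x$. We may set $\theta_y=0$, because of the factor $\theta_y$ in front. We may set $\theta_z=\omega_{LR}$, because of the last factor. The product then becomes $A_1\cdots A_N$, with $A_i$ as in (\ref{A}). Since $\Psi$ has $N$ brackets, only the summand $\theta_z$ of the last factor contributes. The result is $\pm ab\,\langle\Psi,A_1\cdots A_N\rangle$, and Lemma \ref{kz} applies.

The row entry is the pairing of $\Psi$ with
$$
a\,\lambda\prod_{i=1}^{N+1}\big((\theta_1+\omega_{Li})\,v_1+\theta_2\,v_2\big).
$$
It vanishes, because $a\theta_2=0$ and $\lambda v_1=0$. In the same way the column entry vanishes, because $\theta_1b=0$ and $v_2\mu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By $T$-equivariance, parity and (\ref{bases}),
$$
H(\Omega)=a\,\lambda p+\dot\beta(u_1,u_2)+b\,p'\mu+\chi
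$$
for some $p,p'\in U$ and some corner element $\chi$ with $d\chi=0$. The count in the proof of Lemma \ref{tangent} shows that we may take $p$ and $p'$ homogeneous of degree $N$.

A corner element has zero product with everything. So the last term of (\ref{delta}) involves only the unary component $H_1$, applied to $ab$. This component has $N$ internal vertices. It therefore raises the multidegree by $N(1,1,1)$, and $H_1(ab)=0$. Thus (\ref{delta}) reads
$$
dH(\Omega)+\Omega\,H(\Omega)+H(\Omega)\,\Omega=-\Psi(\Omega).
$$
By (\ref{products}) and Lemma \ref{PsiOmega}, the row, the column and the corner of this equation are
\begin{equation}\label{three}
p\,v_1+u_1\in v_1U,\qquad v_2\,p'+u_2\in Uv_2,\qquad p+p'=\pm\psi_\gamma\ \text{ in }\bar U .
\end{equation}

By Lemma \ref{lie}(i), the first two relations give $u_i=[v_i,g_i]$ with $g_i\in\ff$ of degree $N$. Substituting back, we find $(p-g_1)v_1\in v_1U$ and $v_2(p'+g_2)\in Uv_2$. Hence $p-g_1\in v_1U$ and $p'+g_2\in Uv_2$. The third relation now says that $g_1-g_2=\pm\psi_\gamma$ in $\bar U$. By Lemma \ref{lie}(ii) the same equality holds in $\ff$. Therefore
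$$
(u_1,u_2)=\big([v_1,g_1],\ [v_2,g_1]\big)\mp\big(0,\ [v_2,\psi_\gamma]\big).
$$
After the substitution $v_i=V_i$, the first pair contributes the coboundary of the vector field $g_1(V_1,V_2)$, up to sign. With (\ref{flow}) this proves the formula of the theorem. The criterion for being a coboundary is Lemma \ref{cob}. \hfill$\square$

\section{\bf Classification of formality maps}

\subsection{Proof of Corollary \ref{group}}
Write $\gamma=\sum_N\gamma_N$ and $\psi_\gamma=\sum_N\psi_N$. The $L_\infty$ automorphism $F_\tau=\exp(\tau\gamma)$ acts on formal Poisson structures as the flow of $Q_\gamma$. Let $V_2(\tau)$ solve
$$
\frac{dV_2(\tau)}{d\tau}=\sum_N\hbar^N\big[V_2(\tau),\psi_N(V_1,V_2(\tau))\big],\qquad V_2(0)=V_2 .
$$
Then $V_2(1)=g^{-1}V_2\,g$. Put $\pi_\tau=\hbar\pi(V_1,V_2(\tau))$. By Theorem \ref{main},
$$
\frac{d\pi_\tau}{d\tau}=Q_\gamma(\pi_\tau)+[\pi_\tau,Y_\tau],
$$
where $Y_\tau$ is divisible by $\hbar$ and is polynomial in $\tau$ in each order. The tangent map of $F_{-\tau}$ is a chain map. So the derivative of the path $F_{-\tau}(\pi_\tau)$ is a coboundary of the same kind, and this path stays in the gauge class of $\pi_0$. Hence $F_1(\pi_0)$ is gauge equivalent to $\pi_1$. \hfill$\square$

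\subsection{Graph flows and polynomial identities}

\subsubsection{\bf Proposition}\label{PI}
{\em Let $\gamma$ be a cocycle of degree zero and weight $N$. The cocycles $Q_\gamma(\pi(V_1,V_2))$ are coboundaries for all $V_1,V_2\in\Vect(\A^m)$ if and only if $[v_2,\psi_\gamma]$ is an identity of $\Vect(\A^m)$. If $m\geq N/2+1$, this happens only for $\psi_\gamma=0$.}

\begin{proof}
Put $S=[v_2,\psi_\gamma]$. If $S$ is an identity, then all these cocycles are coboundaries by Theorem \ref{main}.

Conversely, suppose that they are coboundaries. Take $V_1=\sum_i(m+i)\,t_i\p_i$. Its eigenvalues are distinct and non-resonant, so its centralizer consists of the diagonal linear fields. Let $V_2$ be any field of the form $\sum_it_i^2\p_i+O(t^3)$. By Theorem \ref{main} there is a diagonal linear field $Y_0$ with $[V_2,Y_0]=S(V_1,V_2)$. Each monomial of $S$ contains $v_2$ at least twice, so the right-hand side is $O(t^3)$. Comparing quadratic terms gives $Y_0=0$. Hence $S(V_1,V_2)=0$.

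At the point $(1,\ldots,1)$ the field $V_1$ is non-zero, and $V_2$ can have any prescribed finite jet. All non-vanishing formal vector fields are conjugate. So $S$ vanishes on a dense set of pairs of jets, and it is an identity.

Finally, $\Vect(\A^m)$ contains $\mathfrak{gl}_m$, and the algebra of $m\times m$ matrices has no non-zero identity of degree less than $2m$. The polynomial $S$ has degree $N+1$, and it is non-zero if $\psi_\gamma\neq0$.
\end{proof}

\subsubsection{\bf Proof of Corollary \ref{star}}
By \cite{Do}, the two formality maps differ up to homotopy by $\exp(\gamma)$, where $\gamma=\gamma_N+\gamma_{N+1}+\ldots$ and $\gamma_N$ is not exact. Choose $\pi=\pi(V_1,V_2)$ such that $Q=Q_{\gamma_N}(\pi)$ is not a coboundary. This is possible by Proposition \ref{PI}, and for $N=3$ by the example in \S1.1.

A formality map induces a bijection on gauge classes. So if the two quantizations were equivalent, there would be $Y\in\hbar\cT(X\times Z)[[\hbar]]$ with
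$$
e^{\ad_Y}\pi-\pi=\hbar^NQ+O(\hbar^{N+1}).
$$
The operator $(e^{\ad_Y}-1)/\ad_Y$ is invertible and equals $1$ modulo $\hbar$. Hence $[Y,\pi]=\hbar^NQ+O(\hbar^{N+1})$. The coefficient of $\hbar^N$ shows that $Q$ is a coboundary, which is a contradiction. \hfill$\square$

\subsection{Proof of Theorem \ref{fixed}}
{\sc Part} (i). A graph cochain of degree zero and weight $N$ acts on $\cT(\A^d)$ by a symmetric polydifferential operator with constant coefficients, of arity $N+1$ and total order $4N$. The space of such operators has a basis indexed by multisets of monomials in $d$ even and $d$ odd variables. There are $s_j=O(j^{d-1})$ monomials of degree $j$. So for every $0<\varepsilon\leq1$ the dimension of this space is at most
$$
e^{4N\varepsilon}\prod_{j\geq1}(1-e^{-j\varepsilon})^{-s_j}\leq\exp\big(4N\varepsilon+C'\varepsilon^{-d}\big).
$$
Take $\varepsilon=N^{-1/(d+1)}$. We find that the cocycles which act by the zero operator have codimension at most $\exp(CN^{d/(d+1)})$ among all cocycles of weight $N$. This bounds $r_d(N)$.

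Since $\grt_1$ grows exponentially, for large $N$ some non-exact cocycle $\gamma$ acts by zero. Composition with $\exp(\gamma)$ changes the homotopy class of a stable formality map \cite{Do}, but it does not change the map on $\A^d$.

\smallskip

{\sc Part} (ii). Let $\psi_\gamma\in\fk_d$ have weight $N$. Then $\gamma$ acts on $\cT(\A^d)$ as $\delta h$ for some cochain $h$ of arity $N$. By \S\ref{G}, for any $V_1,V_2\in\Vect(\A^{d-3})$ we may regard $\pi=\pi(V_1,V_2)$ as an even element of $\cT(\A^d)$ with $[\pi,\pi]=0$. Evaluating on it gives $Q_\gamma(\pi)=[\pi,h(\pi)]$. Now apply Proposition \ref{PI}. The subspace $\fk_d$ is graded, so this proves (ii).

\smallskip

{\sc Part} (iii). Let $\mathcal R=\K[f,f',f'',\ldots]$ with its derivation $\p$. Substitute $v_1=\p$ and $v_2=f\p$, and define $F_\psi\in\mathcal R$ by $[v_2,\psi]=F_\psi\,\p$. If $\psi$ has weight $N$, then each monomial of $F_\psi$ contains $N$ derivatives. By (ii), $F_\psi=0$ for $\psi\in\fk_d$. So it suffices to bound from below the image of the map $\psi\mapsto F_\psi$.

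For $F\in\mathcal R$ let $E_F$ be the derivation which commutes with $\p$ and sends $f$ to $F$. The substitution intertwines $D_\psi$ with $E_{F_\psi}$. Hence $\psi\mapsto F_\psi$ is a morphism of Lie algebras for the bracket $\{F,F'\}=E_F(F')-E_{F'}(F)$. The part of $F_{\sigma_n}$ of lowest degree in $f$ is
$$
F_n=f\,f^{(n)}-f'f^{(n-1)}\neq0 .
$$
So for a Lie word in $r$ of the $\sigma_n$, the part of degree $r+1$ of its image is the same word in the $F_n$.

Let $\ell_F=\sum_j(\p F/\p f^{(j)})\,\p^j$ be the linearization of $F$. By the chain rule,
$$
\ell_{\{F,F'\}}=[\ell_{F'},\ell_F]+E_F(\ell_{F'})-E_{F'}(\ell_F).
$$
Suppose that $\ell_F=f\p^n+\ldots$ and $\ell_{F'}=c\,\p^k+\ldots$ with $n,k\geq2$. Then the last two terms have order less than $n+k-1$, and
$$
\ell_{\{F,F'\}}=(kf'c-nf\,\p c)\,\p^{n+k-1}+\ldots .
$$
Put $k_j=n_1+\ldots+n_j-j+1$. It follows that the linearization of $\{F_{n_r},\{\ldots,\{F_{n_2},F_{n_1}\}\ldots\}\}$ is $c_r\,\p^{k_r}+\ldots$, where
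$$
c_1=f,\qquad c_{j+1}=\big(k_j(I+J)-k_{j+1}I-I\big)\,c_j .
$$
Here $I=f\p$, and $J$ is multiplication by $f'$. In particular $c_2=(n_1-n_2)ff'$. This proves the assertions about $\sigma_n$ and $[\sigma_n,\sigma_{n'}]$.

The element $c_r$ is a polynomial of degree less than $r$ in $n_1,\ldots,n_r$. So its values for $n_j\in\{3,5,\ldots,2r+1\}$ span the same space $\mathcal S_r$ as its coefficients. Pass to the variables $k_1,\ldots,k_r$. The part of top degree is the ordered product of the operators $k_j(I+J)-k_{j+1}I$, applied to $f$. Different choices of one summand in each factor give different monomials in the $k_j$. Hence $\mathcal S_r$ contains every word of length $r-1$ in $I$ and $J$, applied to $f$.

The operator $\ad_I^{\,j}(J)$ is multiplication by $I^j(f')=f^jf^{(j+1)}+\ldots$, where the omitted terms involve only lower derivatives. These elements are algebraically independent. So $\dim\mathcal S_r\geq p(r-1)$, where $p$ is the partition function.

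Choose $p(r-1)$ tuples $(n_1,\ldots,n_r)$ as above with linearly independent $c_r$. The corresponding Lie words in the $\sigma_n$ have weight at most $r(2r+1)$. Their images in $\mathcal R$ are linearly independent. Indeed, a relation splits by weight, and in a fixed weight $k_r$ is fixed, so the relation would pass to the $c_r$. Thus
$$
\sum_{n\leq r(2r+1)}r_d(n)\geq p(r-1).
$$
Since $\log p(r)$ grows like a constant times $\sqrt r$, this proves (iii). \hfill$\square$

\subsubsection{\bf Remarks}
(i) The two odd coordinates are needed in our construction. We make no claim about Poisson bivectors on ungraded manifolds, which are the subject of the questions in \cite{Ki,JK}.

(ii) Corollary \ref{group} computes the difference between any two stable quantizations of $\pi(V_1,V_2)$. It does not compute the star product itself. We expect the latter to be generated by the functions on $Z$ and two elements of square zero, which normalize them through the two monodromies of the connection on the pair of pants. We have not proved this.

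(iii) We do not know whether the identities of vector fields on $\A^m$, for $m$ large compared with $d$, force an element of $\grt_1$ to lie in $\fk_d$. That would be a converse to Theorem \ref{fixed}(ii).

\end{document}
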